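\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\swapnumbers
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Kummer rigidity and the iterated logarithm]{Kummer rigidity and a law of the iterated logarithm for surface automorphisms}
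\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how singular the measure of maximal entropy of a compact complex surface automorphism is. Outside of the Kummer examples, it has smaller dimension than its support, it is singular with respect to the Hausdorff measure of its own dimension, and the masses of small balls obey a law of the iterated logarithm with a positive and finite constant. The result covers all K3 surfaces, projective or not.
\end{abstract}

\maketitle

\section{Introduction}

An automorphism $T$ of a compact complex surface $X$ with topological entropy $h>0$ has a unique measure of maximal entropy $\mu$; see \cite{Ca,DD}. The pair $(X,T)$ is a \emph{Kummer example} if $X$ is a modification of a finite quotient of a complex torus and $T$ is induced by an affine map. In that case $\mu$ is the image of the Haar measure. Cantat--Dupont \cite{CD}, for projective surfaces, and Filip--Tosatti \cite{FT}, for the remaining ones, proved that in every other case $\mu$ is singular with respect to volume. Jang \cite{Ja} has a partial extension to hyperk\"ahler manifolds.

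These theorems do not say how singular $\mu$ is, and they carry no information when its support is small, for instance when it lies in the real locus of a real surface. For rational maps of $\mathbb P^1$ much more is known. Zdunik \cite{Zd} showed that, apart from Latt\`es, Chebyshev and power maps, the measure of maximal entropy has smaller dimension than the Julia set. Its exact size is then given by the law of the iterated logarithm of Przytycki--Urba\'nski--Zdunik \cite{PUZ}, which goes back to Makarov's work on harmonic measure \cite{Ma}.

The goal of this article is to prove both statements for surface automorphisms, with no hyperbolicity assumption.

\subsection{Main statements}
Let $\chi^s<0<\chi^u$ be the Lyapunov exponents of $\mu$. Its Hausdorff dimension is $\delta=h/\chi^u+h/|\chi^s|$. For small $r$ put
\[
 \mathcal L(r)=\sqrt{2\log(1/r)\,\log\log\log(1/r)}.
\]

\begin{theorem}\label{main}
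Let $T$ be an automorphism of a compact complex surface with positive topological entropy, and suppose that it is not a Kummer example. Then:
\begin{enumerate}
\item[(i)] $\dim_H\mu<\dim_H(\supp\mu)$.
\item[(ii)] There is $\sigma\in(0,\infty)$ such that for $\mu$-a.e.\ $x$
\[
\limsup_{r\to0}\frac{\log\big(\mu(B(x,r))/r^\delta\big)}{\mathcal L(r)}=\sigma,\qquad
\liminf_{r\to0}\frac{\log\big(\mu(B(x,r))/r^\delta\big)}{\mathcal L(r)}=-\sigma.
\]
\item[(iii)] Let $\cH_c$ be the Hausdorff measure with gauge $r^\delta e^{c\mathcal L(r)}$. Then $\mu$ is singular with respect to $\cH_c$ for $c\le\sigma$, and absolutely continuous for $c>\sigma$.
\end{enumerate}
\end{theorem}

An absolutely continuous measure has dimension $4$, so each of the three parts implies the theorem of \cite{CD,FT}. Taking $c=0$ shows that volume can be replaced in that theorem by a Hausdorff measure of any dimension, restricted to a set of finite measure. For example, $\mu$ is never absolutely continuous with respect to area on the real locus of a real surface.

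Ruelle's inequality gives $\chi^u\ge h/2$ and $|\chi^s|\ge h/2$, and it is shown in \cite{CD} that two equalities force a Kummer example. One is enough, even when there is no invariant volume form.

\begin{corollary}\label{onesided}
If $\chi^u=h/2$ or $\chi^s=-h/2$, then $(X,T)$ is a Kummer example.
\end{corollary}

The positivity and the finiteness of $\sigma$ come from two separate results. Let $E^u,E^s$ be the Oseledets directions of $\mu$, and $\rho^{u/s}=\log\|DT|_{E^{u/s}}\|$. Two functions are \emph{cohomologous} if they differ $\mu$-a.e.\ by $v\circ T-v$ with $v$ measurable.

\begin{theorem}\label{rigid}
If $\rho^u$ is cohomologous to a $C^\infty$ function on $X$, then $(X,T)$ is a Kummer example.
\end{theorem}

\begin{theorem}\label{cont}
If the entropies of ergodic measures $\nu_k$ tend to $h$, then $\nu_k\to\mu$ and the Lyapunov exponents of $\nu_k$ tend to those of $\mu$.
\end{theorem}

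We obtain no explicit lower bound for $\sigma$ or for the gap in (i), and we do not treat higher dimensions.

\subsection{Proof Outline}
There are four steps.
\begin{itemize}
\item \emph{Step 1:} Under the hypothesis of Theorem \ref{rigid}, the unstable directions at the homoclinic points of a saddle vary holomorphically along its stable manifold, or the same holds for $T^{-1}$ (Section \ref{sec:hom}).
\item \emph{Step 2:} This line field extends to a local foliation, and then to a global one. The classification of Cantat--Favre \cite{CF} gives Theorem \ref{rigid} (Section \ref{sec:fol}).
\item \emph{Step 3:} We prove Theorem \ref{cont} by counting holomorphic discs. By work of Buzzi--Crovisier--Sarig \cite{BCS2}, Birkhoff sums of $\rho^u$ and $\rho^s$ then behave like Brownian motion (Section \ref{sec:cont}).
\item \emph{Step 4:} We express the masses of balls through these sums, and construct horseshoes of dimension larger than $\delta$ (Section \ref{sec:main}).
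\end{itemize}

\medskip
{\bf\noindent Comparison to earlier approaches.}
The proofs in \cite{CD,FT} use absolute continuity to show that the invariant currents restrict to flat metrics on the invariant manifolds. Here these restrictions may live on Cantor sets, and we work with homoclinic orbits instead. Expanding multipliers along such orbits is an idea used by Ji--Xie \cite{JX} in one variable and by Cantat--Dujardin \cite{CDj} for H\'enon maps. The local extension in Step 2 is a holomorphic relative of Journ\'e's lemma \cite{Jo}. The global one is an algebraization argument in the spirit of \cite{Bo}, with Demailly's mass concentration \cite{De2} in place of auxiliary polynomials. Theorem \ref{cont} is the complex counterpart of a theorem of \cite{BCS1} on real surfaces, and its proof adapts the reparametrizations of \cite{Yo,BCS1,Bu}. Step 4 follows the scheme of \cite{PUZ,Zd}.

\section{Preliminaries}

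We write $\lambda=e^h$, $\D_r=\{|z|<r\}$ and $\D=\D_1$. Birkhoff sums are denoted by $S_n$, or by $S_I$ for an interval $I$ of integers. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Currents and areas}
The following facts can be found in \cite{Ca,DD,DS}. The surface $X$ is K\"ahler, and $(T^n)^*$ has norm $O(\lambda^{|n|})$ on $H^{1,1}(X)$. There are closed positive currents $\eta_\pm$ with continuous potentials such that $T^*\eta_\pm=\lambda^{\pm1}\eta_\pm$ and $\mu=\eta_+\wedge\eta_-$. The measure $\mu$ is mixing. If $A$ is a holomorphic disc and $\psi\ge0$ is a test function on $A$, then $\lambda^{-n}T^n_*(\psi[A])$ converges to a multiple of $\eta_-$, and symmetrically for $T^{-1}$.

Let $\hat X$ be the K\"ahler threefold of tangent lines to $X$, and $\hat T$ the induced automorphism.

\begin{lemma}\label{area}
Let $(Z,F)$ be $(X,T^{\pm1})$ or $(\hat X,\hat T^{\pm1})$, and let $\omega$ and $\omega'=\omega+dd^c\vp$ be K\"ahler forms on $Z$. For $r<1$ there is $C$, independent of $\vp$, such that every holomorphic $\zeta\colon\D\to Z$ satisfies
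\[
\int_{\D_r}(F^n\circ\zeta)^*\omega'\le C\lambda^n\Big(1+\int_\D\zeta^*\omega\Big)+C\sup|\vp|.
\]
\end{lemma}
\begin{proof}
The space $H^{1,1}(\hat X)$ is spanned by $H^{1,1}(X)$ and the invariant tautological class. So $(F^n)^*$ has norm $O(\lambda^n)$ on $H^{1,1}(Z)$ in all cases. Choose smooth representatives $\theta(\alpha)$ linearly in the class $\alpha$, and iterate the identity $F^*\theta(\alpha)=\theta(F^*\alpha)+dd^c\gamma(\alpha)$. This gives $(F^n)^*\omega'=\theta_n+dd^cu_n$ with $\theta_n\le C\lambda^n\omega$ and $|u_n|\le C\lambda^n+\sup|\vp|$. Now integrate against a cutoff function.
\end{proof}

\subsection{Branches}\label{branches}
Put $\ve=1/100$. A \emph{box} is a small relatively compact piece of a holomorphic chart, identified with $\D^2$. A \emph{horizontal graph} is a curve $y=\vp(x)$ with $\vp\colon\D\to\overline\D_\ve$ holomorphic. These form a compact space. Vertical graphs are defined symmetrically.

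A \emph{branch} $g$ of length $|g|=n$ from a box $U$ to a box $U'$ is a restriction of $T^n$ which has the form
\[
g(x_0,y_0)=(x_1,y_1)\iff x_0=P(x_1,y_0),\quad y_1=Q(x_1,y_0),
\]
with $P,Q\colon\D^2\to\D_\ve$ holomorphic. We call $(x_1,y_0)$ the \emph{cross coordinates} on its domain $\Dom g$ and on its range $\Ran g$. The \emph{core} of $g$ is given by $|x_1|,|y_0|\le\ve$. We also set $\Dom_{1/2}g=\{|x_1|<\frac12\}\subset\Dom g$ and $\Ran_{1/2}g=\{|y_0|<\frac12\}\subset\Ran g$.

The Schwarz lemma and the contraction principle give the following. A horizontal and a vertical graph cross exactly once. If $A$ is horizontal then so is $gA:=g(A\cap\Dom g)$, and if $B$ is vertical then so is $g^{-1}B$. Branches can be composed. A branch from $U$ to itself has a unique fixed point, which is a saddle. By analytic continuation, distinct branches of the same length between the same boxes have disjoint domains and disjoint ranges.

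All our branches will satisfy, with a uniform constant,
\begin{equation}\label{shadow}
\sum_{j=0}^{|g|}\diam T^j(\Dom g)\le C.
\end{equation}
This property passes to compositions. Indeed, the position of an orbit at the $i$-th junction of a word of $n$ letters is determined up to an error exponentially small in $\min(i,n-i)$, and the Schwarz lemma applies to each letter.

By \eqref{shadow}, Birkhoff sums of length $|g|$ of a smooth function have bounded oscillation on $\Dom g$. In particular the Jacobian $Q_{y_0}/P_{x_1}$ has bounded distortion. Koebe's theorem applies to $P(\cdot,y_0)$ and $Q(x_1,\cdot)$, so there are numbers $u(g),s(g)$ with
\begin{equation}\label{dist}
|P_{x_1}|\asymp e^{-u(g)},\qquad |Q_{y_0}|\asymp e^{-s(g)}\qquad\text{on }\D_{1/2}^2.
\end{equation}
On its core, $g$ expands horizontal graphs by a factor $\asymp e^{u(g)}$ and contracts vertical ones by a factor $\asymp e^{-s(g)}$. Hence $u$ and $s$ are additive under composition up to $O(1)$. Moreover $\Dom_{1/2}g$ contains the $ce^{-u(g)}$-neighborhood of the core, and $\Ran_{1/2}g$ contains the $ce^{-s(g)}$-neighborhood of its image.

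\subsection{Recollections from Pesin theory}\label{pesin}
Fix a small $\alpha_0>0$. A \emph{Pesin block} $\cP$ is the set of points at which, for a given constant $K$ and all intervals $I$,
\begin{equation}\label{block}
\big|S_I\rho^u-|I|\chi^u\big|+\big|S_I\rho^s-|I|\chi^s\big|\le\alpha_0\big(|I|+\dist(0,I)\big)+K.
\end{equation}
We use the graph transform in Lyapunov charts, as in Katok's closing lemma; see \cite{Ka,BP}, and \cite{BLS} for the holomorphic setting. It shows that, if $\alpha_0$ is small enough, a block of positive measure is covered up to a null set by finitely many subsets $\Lambda_i$ of positive measure, each lying near the center of a box $U_i$, with the following properties.
\begin{itemize}
\item If $x\in\Lambda_i$, $T^nx\in\Lambda_j$ and $n\ge n_0$, then $x$ lies in the core of a branch $g_{x,n}$ of length $n$ from $U_i$ to $U_j$. These branches satisfy \eqref{shadow}, and $u(g_{x,n}),s(g_{x,n})\ge cn$.
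\item The local unstable and stable manifolds of $x\in\Lambda_i$ are a horizontal graph $A(x)$ and a vertical graph $B(x)$. They satisfy $g_{x,n}A(x)=A(T^nx)$ and $g_{x,n}^{-1}B(T^nx)=B(x)$.
\end{itemize}
In particular $u(g_{x,n})=S_n\rho^u(x)+O(1)$ and $s(g_{x,n})=-S_n\rho^s(x)+O(1)$.

Let $(U,\Lambda)$ be one of the pairs $(U_i,\Lambda_i)$. Let $\cS$ be the semigroup generated by the branches $g_{x,n}$ from $U$ to itself, and $\cS_n$ its elements of length $n$. Define currents on $U$ by
\[
R^-=\int_\Lambda[A(x)]\,d\mu(x),\qquad R^+=\int_\Lambda[B(x)]\,d\mu(x).
\]
The next statement is a form of the product structure of \cite{BLS} which does not need projectivity.

\begin{proposition}\label{product}
Let $g$ be a branch from $U_i$ to $U$, and $k$ a branch from $U$ to $U_j$.
\begin{enumerate}
\item[(i)] The core of $g$ has measure at most $C\lambda^{-|g|}$, and
\[\mu(\Ran_{1/2}g\cap\Dom_{1/2}k)\le C\lambda^{-|g|-|k|}.\]
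\item[(ii)] For every horizontal graph $A$ and every continuous function $\theta\ge0$ on the space of horizontal graphs,
\[
\liminf_{n\to\infty}\lambda^{-n}\sum_{w\in\cS_n}\theta(wA)\ge c\int_\Lambda\theta(A(x))\,d\mu(x).
\]
The same holds for vertical graphs.
\item[(iii)] $R^\pm\le C\eta_\pm$, and $R^\pm$ have continuous potentials.
\item[(iv)] The image of $(\mu\times\mu)|_{\Lambda_i\times\Lambda_j}$ under $(x,x')\mapsto gA(x)\cap k^{-1}B(x')$ is at most $C\lambda^{|g|+|k|}\mu$. Either branch may be omitted.
\end{enumerate}
\end{proposition}
\begin{proof}
The cross coordinates of $kg$ identify $\Ran g\cap\Dom k$ with $\D^2$. On this set $\lambda^{|k|}\eta_+$ and $\lambda^{|g|}\eta_-$ have uniformly bounded potentials. The Chern--Levine--Nirenberg inequality gives the second bound in (i), and the first is proved in the same way.

By mixing, the integral of $\theta(A(x))$ over $\Lambda\cap T^n\Lambda$ tends to $\mu(\Lambda)$ times its integral over $\Lambda$. For $x\in\Lambda\cap T^n\Lambda$ and $w=g_{T^{-n}x,n}$, the graph $A(x)$ is exponentially close to $wA$. By (i), each $w$ accounts for measure at most $C\lambda^{-n}$. This proves (ii).

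For a suitable cutoff $\psi$ we have $\sum_{w\in\cS_n}[wA]\le T^n_*(\psi[A])$, so (ii) gives $R^-\le C\eta_-$. The potentials of $R^-$ and of $C\eta_--R^-$ are upper semicontinuous and have continuous sum, so they are continuous. The case of $R^+$ is symmetric.

Finally, the measure in (iv) is the wedge product of $\int_{\Lambda_i}[gA(x)]\,d\mu$ and $\int_{\Lambda_j}[k^{-1}B(x')]\,d\mu$. By (iii) for the boxes $U_i$ and $U_j$, these currents are at most $C\lambda^{|g|}\eta_-$ and $C\lambda^{|k|}\eta_+$.
\end{proof}

\section{Homoclinic orbits}\label{sec:hom}

In this section $\rho^u=\phi+v\circ T-v$, with $\phi$ smooth and $v$ measurable.

\subsection{Periodic orbits}
For $g\in\cS$, let $\Psi(g)$ be the value of $S_{|g|}(\rho^u-\phi)$ at the fixed point of $g$, where $\rho^u$ is computed along the unstable direction of this saddle.

\begin{lemma}\label{livsic}
After adding a constant to $\phi$, we have $\Psi=0$ on $\cS$.
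\end{lemma}
\begin{proof}
Choose $K$ with $\mu(|v|>K)<\mu(\Lambda)/2$, and let $g,g'\in\cS$ have the same length. By Proposition \ref{product}(iv), for a.e.\ $(x,x')\in\Lambda^2$ the points $z=A(x)\cap g^{-1}B(x')$ and $z'=A(x)\cap g'^{-1}B(x')$ are $\mu$-generic. By the ergodic theorem there are $m,n\ge n_0$ such that $T^{-m}x$ and $T^nx'$ lie in $\Lambda$, and $|v|\le K$ along the orbits of both $z$ and $z'$ at the times $-m$ and $|g|+n$.

Between these times the two orbits follow the branches $g_+gg_-$ and $g_+g'g_-$, where $g_-=g_{T^{-m}x,m}$ and $g_+=g_{x',n}$. Their unstable directions are tangent to horizontal graphs. Summing $\rho^u-\phi$ along them gives
\[
\Psi(g_+)+\Psi(g)+\Psi(g_-)=O(1),\qquad \Psi(g_+)+\Psi(g')+\Psi(g_-)=O(1).
\]
Hence $|\Psi(g)-\Psi(g')|\le C$. Applying this to high powers of two arbitrary elements of $\cS$ shows that $\Psi(g)/|g|$ is constant.
\end{proof}

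\subsection{Passing near a saddle}
By Proposition \ref{product}(ii) there are distinct $g_0,g_1\in\cS$ of the same length $\ell$. Let $p$ be the fixed point of $g_0$, with multipliers $|a|>1>|b|$. Let $A_0$ and $B_0$ be its local unstable and stable manifolds. Put
\[
t=a^{-n},\qquad t'=b^n,\qquad \vartheta=\max(|a|^{-1},|b|),
\]
and fix $N$ with $\vartheta^N<|b/a|$. In this section \emph{polynomial} means polynomial in the variables and their conjugates. A smooth function near the origin of $\C^2$ is \emph{reduced} if it vanishes on both axes and agrees with a polynomial to order $N$ along both axes. We use the following version of Dulac's normal form.

\begin{lemma}
There are holomorphic coordinates at $p$, a smooth function $f$, and reduced functions $E_1,E_2,\phi_0$ such that
\[
g_0(x,y)=(axe^{E_1},bye^{E_2}),\qquad S_\ell\phi=\log|a|+f\circ g_0-f+\phi_0.
\]
\end{lemma}
\begin{proof}
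Take $A_0,B_0$ as axes and linearize $g_0$ on each of them. Multiplying a coordinate by $e^f$ changes the corresponding $E_i$ by $f\circ g_0-f$, so the three normalizations are of the same kind. A term $\gamma(x)y^i\bar y^j$ is removed, at the cost of terms of higher order in $y$, by solving $\beta f(ax)-f(x)=\gamma(x)$ with $\beta=b^i\bar b^j$. The series $\sum_{n\ge1}\beta^{-n}\gamma(a^{-n}x)$ is a solution when $\gamma$ vanishes to high enough order at $0$, and $\gamma(0)=0$ suffices if $i=j=0$. It is holomorphic if $\gamma$ is.

We first use this, and its analogue on the other axis, to make the three functions vanish on the axes. Then, by induction on $i+j\le N$, we remove from each coefficient everything but a Taylor polynomial of large degree. These corrections are so flat in $x$ that they do not affect the expansion to order $N$ along $\{x=0\}$, which is treated in the same way.
\end{proof}

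Rescale so that this chart contains $\D_4^2$ and lies in $\Dom g_0$. For large $n$ and $(x,y)\in\D_3^2$ there is an orbit $(x_j,y_j)_{0\le j\le n}$ of $g_0$ in the chart with $y_0=y$ and $x_n=x$. Write
\[
x_0=t\,\xi(x,y),\qquad y_n=t'\zeta(x,y),\qquad \Sigma(x,y)=\sum_{j<n}\phi_0(x_j,y_j).
\]
These functions depend on $n$. Call a sequence of functions on $\D_2^2$ \emph{tame} if it converges in $C^\infty$, and differs from a sequence of polynomials of bounded degree by $o(|tt'|)$ in every $C^r$ norm.

\begin{lemma}
The sequences $\xi,\zeta,\log\xi_x,\log\zeta_y,\Sigma$ are tame, with limits $x,y,0,0,0$.
\end{lemma}
\begin{proof}
We have $x_j=a^{j-n}xe^{e_j}$ and $y_j=b^jye^{e'_j}$, where
\[
e_j=-\sum_{j\le i<n}E_1(x_i,y_i),\qquad e'_j=\sum_{i<j}E_2(x_i,y_i).
\]
The $E_i$ are divisible by $xy$, and $|x_iy_i|\le C\vartheta^n$. So this is a fixed point equation for $(e_j,e_j')$ whose right side has size and Lipschitz constant $O(n\vartheta^n)$. Iterate it $N$ times starting from $0$, replacing the $E_i$ by their polynomial parts and the exponentials by Taylor polynomials of degree $N$. This approximates $e_j,e'_j$ by polynomials of bounded degree, with error $O((n\vartheta^n)^N)$. Cauchy's estimates handle the derivatives, and the first four assertions follow. For the last one, $\phi_0$ differs from a polynomial vanishing on the axes by a smooth combination of monomials of degree $N$ in each variable.
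\end{proof}

\subsection{Composing homoclinic orbits}
Each $g\in\cS$ maps exactly one point of $A_0$ to $B_0$. Let $\cG$ be the set of $g$ for which this point and its image have the form $(x_g,0)$ and $(0,y_g)$ in the normal chart, with $|x_g|,|y_g|<1$. It contains $g_0$, and $g_0^ngg_0^n$ for any $g\in\cS$ and large $n$. For $g=g_0^ng_1g_0^n$ both $x_g$ and $y_g$ are nonzero.

For $g\in\cG$ write $gA_0$ as $y=\vp_g(x)$ near $(0,y_g)$, and $g^{-1}B_0$ as $x=\psi_g(y)$ near $(x_g,0)$. Put
\[
m_g=\vp_g'(0),\qquad l_g=\psi_g'(0).
\]
Let $r_g\neq0$ be the upper left entry of $Dg(x_g,0)$, and $j_g$ its determinant. Finally let $\Phi_g=S_{|g|}\phi-f\circ g+f$.

As $n\to\infty$ the fixed point of $g_0^ng$ tends to $(x_g,0)$. Its unstable multiplier is $a^n(r_g+o(1))$, and the sum of $\phi$ along its orbit is $n\log|a|+\Phi_g(x_g,0)+o(1)$. Lemma \ref{livsic} therefore gives
\begin{equation}\label{homid}
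\log|r_g|=\Phi_g(x_g,0)\qquad(g\in\cG).
\end{equation}

Now let $g,k\in\cG$ and $w=kg_0^ng$, which lies in $\cG$ for large $n$. For small parameters $\tau,\tau'\in\C$ let $(x,y)$ be the solution near $(x_k,y_g)$ of
\[
y=\vp_g(\tau\xi(x,y)),\qquad x=\psi_k(\tau'\zeta(x,y)).
\]
Below, $\xi,\zeta,\Sigma$ and their derivatives are evaluated at $(x,y)$, while $\vp'=\vp_g'(\tau\xi)$ and $\psi'=\psi'_k(\tau'\zeta)$. Set
\[
\gamma=\tau'\Big(\zeta_x+\frac{\tau\vp'\xi_x\zeta_y}{1-\tau\vp'\xi_y}\Big),\qquad
\Delta=(1-\tau\vp'\xi_y)(1-\psi'\gamma).
\]
For $(\tau,\tau')=(t,t')$, the curve $g_0^ngA_0$ meets $k^{-1}B_0$ at $(x,\tau'\zeta)$ with slope $\gamma$. For these values of the parameters, the chain rule gives
\begin{align}
t\,r_w&=r_g(\tau\xi)\,r^*_k(\tau'\zeta)\,\Delta/\xi_x,\qquad
(t/t')\,j_w=j_g(\tau\xi)\,j^*_k(\tau'\zeta)\,\zeta_y/\xi_x,\label{rj}\\
y_w&=Y_k(\tau'\zeta),\qquad
m_w=M_k(\tau'\zeta)+\frac{j_k^*(\tau'\zeta)}{r_k^*(\tau'\zeta)^2}\cdot\frac{\gamma}{1-\psi'\gamma}.\label{ym}
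\end{align}
Here $r_g(\cdot),j_g(\cdot)$ are the upper left entry and the determinant of $Dg$ along $A_0$, as functions of the abscissa of the image point. Likewise $r_k^*,j_k^*$ are these quantities for $k$ along $k^{-1}B_0$, as functions of the ordinate. Along the same curve, $Y_k$ is the second component of $k$, and $M_k$ is the slope of the image of the horizontal direction. In particular $Y_k(0)=y_k$, $M_k(0)=m_k$ and $Y_k'(0)=j_k/r_k\ne0$.

We regard the right sides of these formulas as functions of $(\tau,\tau')$. They converge in $C^\infty$ near the origin as $n\to\infty$, and the limits are obtained by putting $\xi=x$ and $\zeta=y$. In the limit
\begin{equation}\label{limit}
x=x_k+\tau'l_ky_g+\cdots,\quad y=y_g+\tau m_gx_k+\cdots,\quad \gamma=\tau\tau'm_g+\cdots.
\end{equation}
When $\tau=0$ we have $y=y_g$, and $x,\gamma,\Delta$ depend on $g$ only through $y_g$. Their Taylor coefficients in $\tau'$ are then polynomials in the derivatives of tame sequences at $(x_k,y_g)$. Expanding to order $N$, we obtain the following principle.

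\smallskip
$(*)$ \emph{Consider a polynomial in tame sequences evaluated at $(x,y)$ and in smooth functions of $(\tau'\zeta,\gamma)$ which do not depend on $g$. For fixed $k$, its value at $(\tau,\tau')=(0,t')$ is a polynomial in $y_g$, of degree bounded independently of $n$ and $k$, up to an error $o(|tt'|)$. The symmetric statement holds at $(t,0)$, with $x_k$ in place of $y_g$.}
\smallskip

We will discard such terms by taking finite differences. A \emph{weight of order $d$} is a finitely supported function $e\colon\cG\to\R$ such that $\sum_g e(g)q(y_g)=0$ for all polynomials $q$ of degree at most $d$. The numbers $\sum_g e(g)m_g$ form a real subspace of $\C$. It decreases with $d$, and we let $V_m$ be its eventual value. By linear duality, if a real linear form $L$ vanishes on $V_m$, then $L(m_g)$ is a polynomial in $y_g$. Define $V_l$ in the same way from $(x_g,l_g)$. Let $V_x,V_y\neq0$ be the real spans of the $x_g$ and of the $y_g$.

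In the next two proofs, limits are taken along a sequence of $n$ for which $t/|t|\to1$ and $t'/|t'|\to1$.

\begin{lemma}\label{transport}
Let $\Theta(y,m)$ be a real polynomial which vanishes at $(y_g,m_g)$ for all $g\in\cG$. For $k\in\cG$ put $\mathbf v_k=(Y_k'(0),M_k'(0))$. Then the differential of $\Theta$ at $(y_k,m_k)$ vanishes on
\[
z\,\mathbf v_k\quad(z\in V_y)\qquad\text{and on}\qquad z\big(x_k\mathbf v_k+(0,j_k/r_k^2)\big)\quad(z\in V_m).
\]
Moreover $V_mV_x\subset V_y$ and $V_lV_y\subset V_x$.
\end{lemma}
\begin{proof}
Let $\Gamma(\tau,\tau')$ be the pair of functions in \eqref{ym}. Then $\Theta(\Gamma(t,t'))=0$ and $\Gamma(\tau,0)=(y_k,m_k)$. By \eqref{limit},
\begin{align*}
\Gamma(t,t')&=(y_k,m_k)+t'y_g\mathbf v_k+o(|t'|),\\
\Gamma(t,t')&=\Gamma(0,t')+tt'm_g\big(x_k\mathbf v_k+(0,j_k/r_k^2)\big)+o(|tt'|).
\end{align*}
The first line gives the first assertion. For the second, apply $\Theta$ to the second line and sum over $g$ against a weight of large order. By $(*)$, the terms $\Theta(\Gamma(0,t'))$ contribute $o(|tt'|)$.

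If $V_y=\C$ the inclusion $V_mV_x\subset V_y$ is trivial. Otherwise take for $\Theta$ a linear form in $y$ with kernel $V_y$. The first assertion shows that $Y_k'(0)$ is real, and then the second shows that $V_mx_k\subset V_y$. The other inclusion follows by exchanging $T$ and $T^{-1}$.
\end{proof}

\begin{lemma}\label{bilinear}
Let $\alpha\in\C$. Let $F_g,F_k^*$ be smooth real germs vanishing at $0\in\C$, and let $Z$ be a real tame sequence with limit $0$. Suppose that
\[
H(\tau,\tau')=F_g(\tau\xi)+F^*_k(\tau'\zeta)+\Re(\alpha\log\Delta)+Z(x,y)
\]
vanishes at $(t,t')$ for all $g,k\in\cG$ and all large $n$. Then $\Re(\alpha V_mV_l)=0$.
\end{lemma}
\begin{proof}
First, $H(t,t')-H(0,t')=dF_g(tx_k)+o(|t|)$, with differentials taken at $0$. By $(*)$ there is $d$ such that every weight of order $d$ annihilates $g\mapsto dF_g(x_k)$. So for each $z\in V_x$, the function $g\mapsto dF_g(z)$ is a polynomial in $y_g$ of degree at most $d$. Symmetrically, $k\mapsto dF^*_k(z)$ is a polynomial in $x_k$ for $z\in V_y$.

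Next, \eqref{limit} gives
\begin{multline*}
H(t,t')-H(0,t')-H(t,0)+H(0,0)\\
=dF_g(tt'l_ky_g)+dF_k^*(tt'm_gx_k)-\Re(\alpha tt'm_gl_k)+o(|tt'|).
\end{multline*}
Let $z\in V_m$ and $z'\in V_l$ be given by weights $e$ and $e'$ of large order. Sum against $e(g)e'(k)$, divide by $|tt'|$ and pass to the limit. By $(*)$,
\[
\sum_ge(g)\,dF_g(z'y_g)+\sum_ke'(k)\,dF_k^*(zx_k)=\Re(\alpha zz').
\]
By Lemma \ref{transport}, $z'y_g\in V_x$. Expanding $z'y_g$ in a real basis of $V_x$ shows that $dF_g(z'y_g)$ is a polynomial in $y_g$ of degree at most $d+1$. So the first sum vanishes, and likewise the second.
\end{proof}

\subsection{The dichotomy}

\begin{proposition}\label{dich}
After replacing $T$ by $T^{-1}$ if necessary, there is a holomorphic polynomial $q$ with $m_g=q(y_g)$ for all $g\in\cG$.
\end{proposition}
\begin{proof}
We have $\Phi_w=\Phi_g+n\log|a|+\Sigma+\Phi_k\circ g_0^ng$. Combining this with \eqref{homid} and \eqref{rj} gives the hypothesis of Lemma \ref{bilinear} with $\alpha=1$. Here $F_g=\log|r_g(\cdot)|-\Phi_g$, $F_k^*=\log|r^*_k|-\Phi_k$ and $Z=-\log|\xi_x|-\Sigma$. Therefore
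\begin{equation}\label{re}
\Re(V_mV_l)=0.
\end{equation}
Suppose that $V_m$ and $V_l$ are both nonzero. We show that $V_mV_l\subset\R$, which contradicts \eqref{re}.

If one of $V_x,V_y$ is a line then so is the other, by the inclusions in Lemma \ref{transport}. In that case $V_mV_lV_y\subset V_y$ gives $V_mV_l\subset\R$.

Otherwise $V_x=V_y=\C$. By \eqref{re}, $V_m$ is a line. Apply Lemma \ref{transport} to $\Theta=L(m)-q(y)$, where $L$ has kernel $V_m$ and $L(m_g)=q(y_g)$. The differential of $\Theta$ vanishes on $\C\mathbf v_k$, hence on $(0,zj_k/r_k^2)$ for $z\in V_m$. So $j_k/r_k^2$ is real for every $k\in\cG$. Taking $k=g_0$ shows that $tt'$ is real. Consequently
\[
tt'\cdot\frac{r_w^2}{j_w}\cdot\frac{j_g}{r_g^2}\cdot\frac{j_k}{r_k^2}
\]
is real. By \eqref{rj} it tends to $1$, so its argument vanishes for large $n$. Again by \eqref{rj}, this is the hypothesis of Lemma \ref{bilinear} with $\alpha=-2i$. Hence $\Im(V_mV_l)=0$, as claimed.

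By symmetry we may now assume that $V_m=0$, so that $m_g=q(y_g)$ for a polynomial $q$. If $V_y$ is a line, we replace $\bar y$ in $q$ by a multiple of $y$. If $V_y=\C$, we apply Lemma \ref{transport} to the real and imaginary parts of $m-q(y)$ and find that $\partial q/\partial\bar y$ vanishes at every $y_k$. The same lemma shows that if a polynomial in $y$ vanishes at every $y_k$ then so do its derivatives, so that it is zero. Thus $q$ is holomorphic.
\end{proof}

\section{From a line field to a Kummer example}\label{sec:fol}

We assume the conclusion of Proposition \ref{dich}, and return to the coordinates of the box $U$.

The slope $q(y)$ defines a holomorphic line field $\cE$ along $B_0$ near $p$, transverse to $B_0$. It is $g_0$-invariant, because this holds at the points $y_g$, which accumulate at $0$. Pulling back by powers of $g_0$ extends it to all of $B_0$. Pulling back by $k\in\cS$ then defines $\cE$ along $k^{-1}B_0$. For all $g,k\in\cS$, the field $\cE$ is transverse to $k^{-1}B_0$, and is tangent to $gA_0$ at the point $gA_0\cap k^{-1}B_0$.

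\subsection{A local foliation}

\begin{proposition}\label{local}
There is a holomorphic line field $\cF$ on a bidisc $\Omega$ centered at $p$ with the following property. For large $m$ and all $g\in\cS$, it is tangent to $g_0^mgA_0$ and it agrees with $\cE$ along $(gg_0^m)^{-1}B_0$.
\end{proposition}
\begin{proof}
In the construction we only use words in $g_0$ and $g_1$.

\emph{A uniform bound.} Along $B=w^{-1}B_0=\{x=\psi(y)\}$, describe $\cE$ by the holomorphic function $e_B=dy/(dx-\psi'dy)$ on $\D$. Write $\|\cdot\|_r$ for the supremum on $\D_r$. The differential of $g_i$ acts affinely on this coordinate, so for $i=0,1$
\[
\|e_{g_i^{-1}B}\|_{1/2}\le C(1+\|e_B\|_\ve).
\]
Fix $K$ disjoint graphs $gA_0$. They cross $B$ at uniformly separated points, with ordinates in $\overline\D_\ve$, at which $|e_B|\le1$. Interpolation at these points gives $\|e_B\|_\ve\le C_K+20^{-K}\|e_B\|_{1/2}$. For large $K$ we get $\|e_{g_i^{-1}B}\|_{1/2}\le C+\frac12\|e_B\|_{1/2}$, so the $e_B$ are uniformly bounded on $\D_{1/2}$.

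Now translate $p$ to the origin. By Cauchy's estimates there is $\varrho>0$ such that, on the closed bidisc $\mathbb B$ of radius $\varrho$, the slope $dy/dx$ of $\cE$ is at most $3$ along every such $B$ close to $B_0$.

\emph{Two families of graphs.} Let $r$ be small. Constants below do not depend on $r$. Choose $m$ with $|b|^m\asymp r$, and list the distinct graphs $g_0^mwA_0$ as $y=\vp_i(x)$, $i\ge1$, in order of the length of $w$. The first $2^J$ of them come from the words of $J$ letters, since $g_0A_0=A_0$. All are within $Cr$ of $A_0$. By \eqref{dist}, two of them whose words share exactly $j$ letters on the left are at least $rC^{-j-1}$ apart over $|x|\le\varrho$. For a given word of $J$ letters there are $2^{J-j-1}$ such words. Since $\sum_j(j+1)2^{-j}<\infty$,
\begin{equation}\label{sep}
\prod_{i'\le n,\ i'\ne i}|\vp_i(x)-\vp_{i'}(x)|\ge(r/C)^n\qquad(i\le n,\ |x|\le\varrho).
\end{equation}
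Construct vertical graphs $x=\psi_j(y)$ symmetrically, with the same $r$. Put
\[
\Pi_n=\prod_{i\le n}(y-\vp_i(x)),\qquad \Pi^*_n=\prod_{j\le n}(x-\psi_j(y)).
\]
On $\mathbb B$ we have $|\Pi_n|\ge(\varrho/2)^n$ where $|y|=\varrho$, and $|\Pi^*_n|\ge(\varrho/2)^n$ where $|x|=\varrho$.

\emph{Interpolation.} We look for $G_n$, holomorphic on $\mathbb B$, which equals $\vp_i'$ on the first $n$ horizontal graphs and the slope of $\cE$ on the first $n$ vertical ones. Let $G^*$ be the Lagrange interpolant in $x$ of the data on the vertical graphs. By the analogue of \eqref{sep}, $|G^*|\le(C/r)^n$. The function $(\vp_i'-G^*)/\Pi_n^*$ is holomorphic on the $i$-th horizontal graph, because the data agree at the crossing points. Let $G^{**}$ be the Lagrange interpolant of these functions in $y$, and put $G_n=G^*+\Pi_n^*G^{**}$.

We estimate $G^{**}$ for $|x|=\varrho$. The interpolant of the values $\vp_i'/\Pi_n^*$ is at most $(C/r)^n$, by \eqref{sep}. The function $G^*/\Pi_n^*$ is holomorphic on $|y|\le\varrho$, so its interpolant is given by Hermite's formula
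\[
\frac1{2\pi i}\int_{|z|=\varrho}\frac{G^*(x,z)}{\Pi^*_n(x,z)}\cdot\frac{\Pi_n(x,z)-\Pi_n(x,y)}{\Pi_n(x,z)(z-y)}\,dz.
\]
This is also at most $(C/r)^n$. By the maximum principle $|G_n|\le(C/r)^n$ on $\mathbb B$. The point is that only one factor $r^{-n}$ is lost.

The difference $G_{n+1}-G_n$ is divisible by $\Pi_n\Pi_n^*$. The quotient is at most $(C/r)^{n+1}$ on the distinguished boundary, hence on $\mathbb B$. On the bidisc $\Omega$ of radius $r^{2/3}$ we have $|\Pi_n\Pi_n^*|\le(2r^{2/3})^{2n}$, and so
\[
|G_{n+1}-G_n|\le Cr^{-1}(Cr^{1/3})^n.
\]
For small $r$ the sequence $G_n$ converges on $\Omega$. Let $\cF$ be the line field whose slope is the limit.

If a graph $gA_0$, with $g\in\cS$, is close to $A_0$, then $\cF$ is tangent to it at its crossings with all the graphs $x=\psi_j(y)$. These form an infinite relatively compact subset of $gA_0\cap\Omega$, so $\cF$ is tangent to it throughout $\Omega$. The same argument applies to vertical graphs.
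\end{proof}

The germ of $\cF$ at $p$ is $g_0$-invariant, since $g_0$ maps each of the leaves $g_0^mg_1A_0$ to the next one.

\subsection{Algebraization}
Let $\iota\colon\Omega\to\hat X$ be the section given by $\cF$. Fix a K\"ahler form $\omega$ on $\hat X$, and write $z$ for the coordinates on $\Omega$.

\begin{lemma}\label{bounded}
There are a ball $\Omega_0\subset\Omega$ and $C$ such that $\int_{\Omega_0}\iota^*\omega'\wedge dd^c|z|^2\le C$ for every K\"ahler form $\omega'$ cohomologous to $\omega$.
\end{lemma}
\begin{proof}
Fix a ball $\Omega_1\Subset\Omega$ centered at $p$, and $m$ so large that Proposition \ref{local} applies and every $g_0^mA$ crosses every $g_0^{-m}B$ inside $\Omega_1$. Lift $A_0$ to $\hat X$ by its tangent lines, and $B_0$ by $\cE$. For $g\in\cS_n$, the curves $\iota(g_0^mgA_0\cap\Omega)$ are the images under $\hat T^{n+m\ell}$ of disjoint subsets of a fixed compact part of the lift of $A_0$. By Lemma \ref{area} their total $\omega'$-area is at most $C\lambda^n+C_{\omega'}$. The same holds for the curves $\iota((gg_0^m)^{-1}B_0\cap\Omega)$. Divide by $\lambda^n$ and use Proposition \ref{product}(ii). We get
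\[
\int_{\Omega_1}\iota^*\omega'\wedge R\le C,\qquad\text{where }R=(g_0^m)_*R^-+(g_0^m)^*R^+,
\]
and $C$ does not depend on $\omega'$.

By Proposition \ref{product}(iii), $R=dd^cv$ on $\Omega$ with $v$ continuous. Also $(dd^cv)^2\neq0$ on $\Omega_1$, because the two families of graphs cross there. Let $\tilde v\ge v$ be the continuous plurisubharmonic function on $\overline\Omega_1$ with the same boundary values and $(dd^c\tilde v)^2=0$, given by \cite{BT}. Then $\tilde v>v$ at some point. For small $\kappa>0$, the function $v'=\max(v,\tilde v+\kappa(|z|^2-2))$ equals $v$ near $\partial\Omega_1$, and equals the second term on some ball $\Omega_0$. By Stokes' theorem
\[
\int_{\Omega_1}\iota^*\omega'\wedge R=\int_{\Omega_1}\iota^*\omega'\wedge dd^cv'\ge\kappa\int_{\Omega_0}\iota^*\omega'\wedge dd^c|z|^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{algebraic}
The surface $\iota(\Omega)$ is contained in a compact analytic surface of $\hat X$.
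\end{proposition}
\begin{proof}
Choose coordinates $(z_1,z_2,z_3)$ on $\hat X$, centered at a point of $\iota(\Omega_0)$, in which this surface is $\{z_3=0\}$. For an integer $N$ put
\[
v_\kappa=\frac1{2N}\log\big(|z_1|^{2N}+|z_2|^{2N}+|z_3|^2+\kappa\big).
\]
For $\kappa>0$ the mass of $(dd^cv_\kappa)^3$ on $\C^3$ is $1/N$, with the usual normalization of $d^c$. Define $c_N$ by $c_N^3/N=\frac12\int\omega^3$. Let $0\le\psi\le1$ be a cutoff equal to $1$ on a coordinate ball. By Yau's theorem \cite{Ya} we can solve
\[
(\omega+dd^c\vp_\kappa)^3=c_N^3\psi\,(dd^cv_\kappa)^3+a_\kappa\omega^3,\qquad\sup\vp_\kappa=0,
\]
where $a_\kappa\ge\frac12$ is a constant. The comparison principle on the ball gives $\vp_\kappa\le c_Nv_\kappa+C_N$. An $L^1$ limit as $\kappa\to0$ is an $\omega$-plurisubharmonic function with $\vp\le c_Nv_0+C_N$.

By Demailly's regularization theorem \cite[Prop.~3.7]{De1}, there are functions $\vp_m$ with analytic singularities such that $dd^c\vp_m\ge-2\omega$ for large $m$, and
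\[
\vp_m(z)\le\sup_{B(z,r)}\vp+C(1+|\log r|/m).
\]
Take $z=(z_1,z_2,0)$ and $r=|z|^N$. For large $m$ this gives $\vp_m\le(c_N-1)\log|z|+O(1)$ on $\{z_3=0\}$.

Suppose that $\vp_m$ is not identically $-\infty$ on $\iota(\Omega_0)$. The function $\vp_m/2$ is a decreasing limit of smooth K\"ahler potentials \cite{De1}. So the bound of Lemma \ref{bounded} holds for the restriction of $\omega+dd^c\vp_m/2$ to $\iota(\Omega_0)$. The Lelong number of this restriction at the origin is then bounded independently of $N$. But it is at least $(c_N-1)/2$, which tends to infinity. Hence for large $N$ the surface lies in the analytic set $\{\vp_m=-\infty\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We use the theorem of Cantat--Favre \cite[Thm.~3.1]{CF}. It states that a surface automorphism with positive entropy which preserves a singular holomorphic foliation is a Kummer example, and that the foliation is its stable or unstable one. Projectivity is not needed; see \cite[Rem.~3.1]{CF} and \cite[\S3.1]{FT}.

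The Zariski closure $Y$ of $\iota(\Omega)$ is an irreducible $\hat T^\ell$-invariant surface which dominates $X$. On its minimal desingularization, $\hat T^\ell$ induces an automorphism with positive entropy which preserves the tautological foliation. So this is a Kummer example, and the foliation is, say, the unstable one. Its measure of maximal entropy is equivalent to volume, and projects to $\mu$ because the projection is generically finite. Hence for Lebesgue-a.e.\ $x$ the only point of $Y$ above $x$ is $E^u(x)$. Thus $Y$ is the graph of a $T$-invariant foliation of $X$, and the theorem of Cantat--Favre applies to $(X,T)$.
\end{proof}

\section{Continuity of the Lyapunov exponents}\label{sec:cont}

\subsection{Counting discs}
Given a large integer $N$, choose $\kappa>0$ so that $T^N$ maps every ball of radius $3\kappa$ into one of finitely many fixed charts. A holomorphic map $\zeta\colon\D_2\to X$ is \emph{small} if $|\zeta'|\le\kappa$. An \emph{$n$-cover} of a set $E\subset\D$ is a cover by discs $z_i+r_i\D$, with $z_i\in\D$ and $r_i\le\frac12$, such that each map $z\mapsto T^n\zeta(z_i+r_iz)$ is small.

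\begin{lemma}\label{discs}
Let $\zeta$ be small. There are $C$, depending only on $T$, and $C_N$, depending also on $N$, such that:
\begin{enumerate}
\item[(i)] $\D$ has an $N$-cover by $e^{CN}$ discs.
\item[(ii)] The set $E=\{z\in\D:|(T^N\zeta)'(z)|\le\kappa\}$ has an $N$-cover by $CN^4$ discs.
\item[(iii)] For every $L\geq1$, $\D$ has an $L$-cover by $C_NL\lambda^L$ discs.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the Lipschitz bound for $T$.

For (ii), the two components of $(T^N\zeta)'/\kappa$ in a chart are holomorphic and bounded by $e^{CN}$. On $\D_{3/2}$ they are within $1$ of Taylor polynomials of degree $d=O(N)$. Let $Z$ be the set of roots of those polynomials which are not identically zero. For $z\in E$ put
\[
r(z)=\min\Big(c,\ \max\Big(\frac{\dist(z,Z)}{10d},\ e^{-C_1N}\Big)\Big).
\]
If $r(z)\le\dist(z,Z)/10d$, the moduli of the polynomials on $z+2r(z)\D$ are at most twice their moduli at $z$, hence bounded. Otherwise $r(z)\le e^{-C_1N}$. In both cases the reparametrized disc is small, provided $c$ is small and $C_1$ is large. By Besicovitch's theorem, extract a cover of $E$ with bounded overlap. It has $O(1)$ discs of radius $c$. The other radii fall into $O(N)$ dyadic ranges, and a disc of radius $r<c$ is centered within $10dr$ of $Z$. So each range contains $O(d^3)$ discs.

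For (iii), there is $a_\kappa>0$ such that a holomorphic map $\D_4\to X$ with area at most $a_\kappa$ is small on $\D_2$, by the mean value inequality for holomorphic curves. For $z\in\D$ let $r(z)$ be the largest $r\le1/10$ for which $T^L\zeta$ has area at most $a_\kappa$ on $z+4r\D$. Extract again a cover with bounded overlap. Its radii fall into at most $C_NL$ dyadic ranges, and within each range the quadrupled discs have bounded overlap. Those with $r<1/10$ carry area exactly $a_\kappa$. The total area on $\D_{3/2}$ is $O(\lambda^L)$ by Lemma \ref{area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
Entropy is upper semicontinuous \cite{Ne}, so $\nu_k\to\mu$. By Ruelle's inequality, $\nu_k$ is of saddle type for large $k$. Let $\hat\nu_k$ be its lift to $\hat X$ by the unstable direction. Along a subsequence $\hat\nu_k\to(1-\theta)\hat\mu^u+\theta\hat\mu^s$, where $\hat\mu^{u/s}$ are the lifts of $\mu$ by $E^{u/s}$. The positive exponent of $\nu_k$ is the integral of a continuous function against $\hat\nu_k$, and the sum of the two exponents is the integral of $\log|\det DT|$. So it suffices to prove that $\theta=0$. Suppose that $\theta>0$.

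Fix a small $\alpha>0$. For large $N$, the open set $O\subset\hat X$ of lines strictly contracted by $DT^N$ has $\hat\mu^s(O)>1-\alpha$. Let $L$ be a multiple of $N$. Call a line \emph{good} if at most $2\alpha L/N$ of its first $L/N$ iterates under $\hat T^N$ lie outside $O$. The good lines form an open set of $\hat\mu^s$-measure at least $\frac12$. Its $\hat\nu_k$-measure is therefore at least $\theta/3$ for large $k$.

Let $\zeta$ be small. Apply Lemma \ref{discs}(ii) at the times spent in $O$, and (i) at the others. We find that the points where the tangent line of $\zeta$ is good have an $L$-cover by at most
\[
2^{L/N}(CN^4)^{L/N}e^{2\alpha CL}\le\lambda^{L/2}
\]
discs, if $\alpha$ is small and $N$ is large.

Take for $\zeta$ a piece of a typical unstable manifold of $\nu_k$. By the ergodic theorem we may assume that it contains a set of positive conditional measure whose points, for all large $n$, have a good unstable direction at no fewer than $\theta n/4$ of the times $0,L,\dots,(n-1)L$. Use the cover above at these times and Lemma \ref{discs}(iii) at the others. The set is covered by at most
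\[
2^n(C_NL\lambda^L)^{(1-\theta/4)n}\lambda^{L\theta n/8}
\]
discs, each of which is small at all the times $0,L,\dots,nL$. For any fixed radius, such a disc is covered by a number of Bowen balls of length $nL$ which does not depend on $n$. Entropy is the decay rate of the unstable conditional measures of Bowen balls \cite{LY}. Hence
\[
h(\nu_k)\le(1-\theta/8)h+\log(2C_NL)/L.
\]
Letting $k\to\infty$ and then $L\to\infty$ gives a contradiction.
\end{proof}

\subsection{The invariance principle}
Buzzi--Crovisier--Sarig \cite{BCS2} prove the following for a smooth diffeomorphism of a closed manifold of any dimension. Suppose that it has a unique measure of maximal entropy $\mu$, that $\mu$ is hyperbolic, and that the conclusion of Theorem \ref{cont} holds. Then the diffeomorphism is strongly positively recurrent. It follows that $\mu$ is coded by a Markov shift with a spectral gap, on which $x$, $E^u(x)$ and $E^s(x)$ are H\"older continuous, and that the almost sure invariance principle holds. For $T$, and likewise for $T^{-1}$, this reads as follows.

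\begin{theorem}[\cite{BCS2} and Theorem \ref{cont}]\label{asip}
Let $\vp$ be a Lipschitz function of $(x,E^u(x),E^s(x))$. There are $\sigma_\vp\in[0,\infty)$ and a Brownian motion $W$, defined on an extension of $(X,\mu)$, such that almost surely
\[
S_n\vp=n\int\vp\,d\mu+\sigma_\vp W(n)+O(n^{1/3}).
\]
If $\sigma_\vp=0$, then $\vp$ is cohomologous to a constant.
\end{theorem}

\begin{corollary}\label{gaps}
There is a Pesin block $\cP$ such that, for $\mu$-a.e.\ $x$ and all large $n$, the orbit of $x$ visits $\cP$ during each of the intervals $\pm[n,n+n^{2/5}]$.
\end{corollary}
\begin{proof}
Put $\vp=|S_N\rho^u/N-\chi^u|+|S_N\rho^s/N-\chi^s|$, with $N$ so large that $\int\vp\,d\mu<\alpha_0/10$. Suppose that the average of $\vp$ along the orbit of a point is at most $\alpha_0$ on every interval containing $0$. Then this point satisfies \eqref{block} with $K=O(N)$. Let $\cP$ be the corresponding block.

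Let $n'=\lfloor n^{2/5}\rfloor$. For a.e.\ $x$, the averages of $\vp$ over intervals of length at least $n'$ which meet $[n,n+n']$ tend uniformly to $\int\vp\,d\mu$. For intervals of positive integers this follows from Theorem \ref{asip} and the bound $|W(j)-W(i)|=O(\sqrt{(j-i)\log j})$. For the others it follows from the ergodic theorem.

If the orbit misses $\cP$ during $[n,n+n']$, this interval is covered by intervals on which the average exceeds $\alpha_0$. For large $n$ they are shorter than $n'$. A subcover of multiplicity at most two shows that the sum of $\vp$ over $[n-n',n+2n']$ is at least $\alpha_0n'/2$. This contradicts $\int\vp\,d\mu<\alpha_0/10$. Negative times are treated in the same way.
\end{proof}

\section{Proof of the main results}\label{sec:main}

From now on the boxes of \S\ref{pesin} are those of the block in Corollary \ref{gaps}.

\subsection{The mass of a ball}
Let $\sigma_u,\sigma_s$ be the constants of Theorem \ref{asip} for $\rho^u$ under $T$ and for $\rho^s$ under $T^{-1}$. Define $\sigma\ge0$ by
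\[
\sigma^2=h^2\Big(\frac{\sigma_u^2}{(\chi^u)^3}+\frac{\sigma_s^2}{|\chi^s|^3}\Big).
\]
It is finite. By Theorem \ref{rigid} it is positive unless $(X,T)$ is a Kummer example.

\begin{proposition}\label{ball}
There is a Brownian motion $W$ on an extension of $(X^2,\mu\times\mu)$ such that, almost surely on the event $(x,x')\in\Lambda^2$, the point $z=A(x)\cap B(x')$ satisfies
\[
\log\mu(B(z,e^{-t}))=-\delta t+\sigma W(t)+O(t^{2/5})\qquad(t\to\infty).
\]
\end{proposition}
\begin{proof}
Suppose that $T^{-m}x$ and $T^nx'$ lie in $\cP$, and put $g=g_{T^{-m}x,m}$ and $k=g_{x',n}$. Then $z$ lies in the core of $k$ and in the image of the core of $g$.

If $s(g),u(k)\le t-C$, then $B(z,e^{-t})\subset\Ran_{1/2}g\cap\Dom_{1/2}k$. By Proposition \ref{product}(i) its measure is at most $C\lambda^{-m-n}$. If $s(g),u(k)\ge t+C$, then $B(z,e^{-t})$ contains all the points $gA\cap k^{-1}B$. By Proposition \ref{product}(iv) its measure is at least $c\lambda^{-m-n}$.

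By Theorem \ref{asip}, $u(k)=n\chi^u+\sigma_uW_1(n)+O(n^{1/3})$. Put
\[
n_t=\frac{t-\sigma_uW_1(t/\chi^u)}{\chi^u}.
\]
The increments of $W_1$ near $t/\chi^u$, over a time $O(t^{1/2}\log t)$, are $O(t^{1/3})$. Hence $u(k)=t+\chi^u(n-n_t)+O(t^{1/3})$ whenever $|n-n_t|\le t^{1/2}$. By Corollary \ref{gaps} there are visits $n=n_t+O(t^{2/5})$ with $u(k)\le t-C$, and others with $u(k)\ge t+C$.

The same holds for $s(g)$, with $m_t=(t-\sigma_sW_2(t/|\chi^s|))/|\chi^s|$. The motion $W_2$ is attached to $x$, and can be taken independent of $W_1$. We conclude that
\[
\log\mu(B(z,e^{-t}))=-h(n_t+m_t)+O(t^{2/5}),
\]
and $\delta t-h(n_t+m_t)$ is a Brownian motion of variance $\sigma^2t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
The law of $z$ is absolutely continuous with respect to $\mu$, by Proposition \ref{product}(iv). So the law of the iterated logarithm for $W$ gives (ii) on a set of positive measure. The two limits in (ii) are $T$-invariant because $T$ is bi-Lipschitz, so (ii) holds almost everywhere. In particular $\dim_H\mu=\delta$.

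By Kolmogorov's test, $W(t)^2>t(2\log\log t+\log\log\log t)$ and $W(t)>0$ for arbitrarily large $t$. At these times $W(t)$ exceeds $\sqrt{2t\log\log t}$ by much more than $t^{2/5}$. Using ergodicity again, the upper density
\[
\limsup_{r\to0}\ \mu(B(x,r))\big/r^\delta e^{c\mathcal L(r)}
\]
is a.e.\ infinite for $c\le\sigma$, and a.e.\ zero for $c>\sigma$. The density theorem of Rogers--Taylor \cite{RT} gives (iii).
\end{proof}

\subsection{The dimension of the support}

\begin{lemma}\label{pressure}
Let $c_u,c_s\ge0$ satisfy $c_u\chi^u+c_s|\chi^s|=h$. Suppose that for all $n$ and $\alpha,\beta>0$, the number of $g\in\cS_n$ with $u(g)\le\alpha$ and $s(g)\le\beta$ is at most $Ce^{c_u\alpha+c_s\beta}$. Then $(X,T)$ is a Kummer example.
\end{lemma}
\begin{proof}
Put $F=c_u\rho^u-c_s\rho^s$, which has mean $h$, and $F(g)=c_uu(g)+c_ss(g)$. Define
\[
M(x)=\sup\{nh-S_nF(x):\ n\ge0,\ T^nx\in\Lambda\}.
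\]
The set $\{M=\infty\}$ is invariant. Suppose that it has full measure, and fix a large $K$. For a.e.\ $x\in\Lambda$ we can then choose $g=g_{x,n}\in\cS$ with $|g|h-F(g)\ge K$.

Let $\nu$ be the image of $\mu|_\Lambda$ under $x\mapsto B(x)\cap(\D\times\{0\})$. For a branch $g$ consider the univalent map $P_g=P(\cdot,0)$, and let $D_g$ be the disc of center $P_g(0)$ and radius $2\ve|P_g'(0)|$. By Koebe's theorem
\[
P_g(\overline\D_\ve)\subset D_g,\qquad 5D_g\subset P_g(\D_{1/2}).
\]
Since $R^+\le C\eta_+$, and $\lambda^{|g|}\eta_+$ has a bounded potential on $\Dom g$, we have $\nu(5D_g)\le C\lambda^{-|g|}$. The discs $D_g$ of the chosen branches cover $\nu$-almost every point. Vitali's lemma gives finitely many of them which are disjoint and satisfy $\sum\lambda^{-|g|}\ge c$. For these branches $\sum e^{-F(g)}\ge ce^K$.

They generate a free semigroup. Indeed, for a word $w$ the point $P_w(0)$ lies in the disc $D_g$ of the letter applied first, so $w$ determines this letter, and then all the others. The sum of $e^{-F(w)}$ over the words of $j$ letters is therefore at least $(ce^{K-C})^j$. On the other hand $(|w|,\lceil u(w)\rceil,\lceil s(w)\rceil)$ takes $O(j^3)$ values on these words, so by hypothesis the sum is $O(j^3)$. For large $K$ this is a contradiction.

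So $M$ is finite almost everywhere. By its definition $M-M\circ T-(h-F)\ge0$. The Birkhoff averages of this function tend to $0$ in measure, so it vanishes, and $F$ is cohomologous to $h$. Also $\rho^u+\rho^s$ is cohomologous to $\log|\det DT|$, through the logarithm of the sine of the angle between $E^u$ and $E^s$. Thus $(c_u+c_s)\rho^u$ is cohomologous to a smooth function, and Theorem \ref{rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Suppose that $\dim_H(\supp\mu)\le\delta$. Take $N$ branches in $\cS_n$ with $u\le\alpha$ and $s\le\beta$. The points with a bi-infinite itinerary in these branches form a horseshoe, which lies in $\supp\mu$ by Proposition \ref{product}(iv). By \S\ref{branches}, two of its points are at distance at least $ce^{-j(\alpha+C)}$ if their first $j$ forward letters differ, and at least $ce^{-j(\beta+C)}$ if their first $j$ backward letters differ. The mass distribution principle for the uniform Bernoulli measure gives
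\[
\Big(\frac1{\alpha+C}+\frac1{\beta+C}\Big)\log N\le\delta.
\]
We linearize this bound, as in the study of measures of maximal dimension in \cite{BW}. Put $\theta=h/(\delta\chi^u)$, so that $1-\theta=h/(\delta|\chi^s|)$. By the Cauchy--Schwarz inequality
\[
\log N\le\delta\theta^2(\alpha+C)+\delta(1-\theta)^2(\beta+C).
\]
The numbers $c_u=\delta\theta^2$ and $c_s=\delta(1-\theta)^2$ satisfy $c_u\chi^u+c_s|\chi^s|=h$. By Lemma \ref{pressure}, $(X,T)$ is a Kummer example, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{onesided}]
By symmetry assume that $\chi^u=h/2$. For $g\in\cS_n$ with $u(g)\le\alpha$, the sets $P_g(\D)\subset\D$ are disjoint and have area at least $ce^{-2\alpha}$. So there are at most $Ce^{2\alpha}$ such branches, and Lemma \ref{pressure} applies with $(c_u,c_s)=(2,0)$.
\end{proof}

\end{document}
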